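# Frobenius with singularities without a freeness hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a holomorphic foliation of dimension $r$ and codimension $q$ on a complex manifold. We prove that if its singular set has dimension at most $r-2$, then $\mathcal F$ is locally defined by a holomorphic map to $\mathbb C^q$. Nothing is assumed about the tangent sheaf, the conormal sheaf or the leaves. It follows that every component of the singular set of any holomorphic foliation has dimension at least $\min(r,q)-1$, and this bound is sharp. In particular, a codimension two foliation on $\mathbb C^4$ cannot have an isolated singularity, which answers a problem of Cerveau and Lins Neto.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n$. A *foliation* $\mathcal F$ of dimension $r\ge1$ and codimension $q=n-r\ge1$ is a saturated involutive coherent subsheaf $T_{\mathcal F}\subset T_X$ of rank $r$. Its singular set $S$ is the locus where $T_X/T_{\mathcal F}$ is not locally free, and $\operatorname{codim}S\ge2$. Locally, $T_{\mathcal F}$ is the kernel of a holomorphic $q$-form $\omega$ with zero set $S$. This form is unique up to a unit.

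We say that a holomorphic map $g=(g_1,\dots,g_q)$ *defines* $\mathcal F$ if
$$dg_1\wedge\dots\wedge dg_q=e\,\omega\qquad\text{with $e$ holomorphic and nowhere zero.}$$
The critical set of $g$ is then exactly $S$. We call $\mathcal F$ *Frobenius at $x$* if such a map exists near $x$. By the classical Frobenius theorem, this holds at every $x\notin S$.

### Previous results

The basic result at singular points is the following.

**Malgrange's theorem** [M1, M2]. *If $\operatorname{codim}S\ge3$ and the conormal sheaf of $\mathcal F$ is locally free, then $\mathcal F$ is Frobenius at every point.*

Local freeness means that $\omega$ is locally a product of holomorphic $1$-forms. It is automatic for $q=1$. For $q\ge2$ it is a strong condition, and it cannot simply be dropped [CL, §2.3]. Without it, two basic questions have remained open.

1. *What is the structure of singular sets of dimension less than $r-1$?* The value $r-1$ is the expected dimension in the theory of Baum and Bott [BB]. Sertöz [Se] discusses this question and gives examples of every dimension $s$ with $q-1\le s<r$.
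2. *How small can $S$ be?* The first unknown case is Problem 1 of Cerveau and Lins Neto [CL]: is there a codimension two foliation with an isolated singularity at $0\in\mathbb C^4$? Non-integrable distributions with this property exist. Cerveau and Lins Neto proved that there is no homogeneous integrable example.

The inequality $\dim S\ge r-1$ for $r\le n/2$ was announced in an early version of [CSu] and is quoted in [CCJS]. It is no longer among the results stated in the current version of [CSu], and we do not use it.

Ribón [R] constructs first integrals at isolated singularities without a freeness hypothesis. He assumes instead that the leaves are closed off the singularity, that holonomy groups are finite, that the separatrices are transverse to a sphere, and that one separatrix is isolated.

### New results

**Theorem A.** *If $\dim_xS\le r-2$, then $\mathcal F$ is Frobenius at $x$.*

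For $q=1$ this is Malgrange's theorem. For $q\ge 2$ it is new, and freeness of the conormal sheaf becomes a conclusion. It answers the first question: singularities of less than the expected dimension are critical points of holomorphic maps.

Theorem A is the case $E=S$ of an extension theorem in which $S$ is arbitrary.

**Theorem B.** *Let $E\subset X$ be an analytic subset with $\dim E\le r-2$. If $\mathcal F$ is Frobenius at every point of $X\setminus E$, then it is Frobenius at every point of $X$.*

The next corollary answers the second question for all $r$ and $q$.

**Corollary 1.** *Every irreducible component of $S$ has dimension at least $\min(r,q)-1$. In particular, a foliation with an isolated singularity has dimension one or codimension one.*

These statements are sharp for every $r$ and $q$:

- The product of the radial foliation of $\mathbb C^{q+1}$ with $\mathbb C^{r-1}$ has $\dim S=r-1$. It has no nonconstant holomorphic first integral at the origin.
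- The map $(z_1,\dots,z_{q-1},\,z_q^2+\dots+z_n^2)$ defines a foliation with $\dim S=q-1$.

Section 5 gives four further consequences. They concern Malgrange's theorem, the Baum–Bott rationality conjecture, Poisson structures, and foliations transverse to spheres.

### Method

The strategy comes from Ribón [R], who builds on Moussu [Mo]. One places a transversal at a regular point of a separatrix and carries its coordinates back to the singular point by holonomy. If the bad set has codimension two, the resulting functions are single-valued and define the foliation. The determinantal bound for critical sets then restricts $\dim S$.

In [R] this transport exists because of the dynamical hypotheses. Our main point is that it exists for dimensional reasons alone. Consider the pairs $(x,y)$ of nearby points on the same local leaf, and write $y=x+tv$. At $t=0$ this relation degenerates to a set of dimension $n+r$ in the variables $(x,v)$. The unknown region $E\times\mathbb C^n$ has dimension at most $n+r-2$, so Hartogs' theorem continues the relation across $E$. The continued relation takes the place of Ribón's total holonomy group.

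The substitution $y=x+tv$ is the usual deformation to the normal cone. The graph of a foliation is also central to the algebraicity criteria of Bost and of Bogomolov–McQuillan. The proofs of Theorems A and B use only standard facts on analytic sets [Ch, GR]. They do not use Malgrange's theorem.

## 2. Three lemmas

Let $p=(p_1,\dots,p_k)$ be a holomorphic submersion from a manifold to $\mathbb C^k$. Call a holomorphic function $u$ *basic* if it is locally a function of $p$. The formula $du=\sum_j(D_ju)\,dp_j$ then defines basic functions $D_ju$. Iterating gives $D^\alpha u$ for every multi-index $\alpha$.

The first lemma is a composite function theorem, in the spirit of those of Malgrange and Moussu–Tougeron.

**Lemma 1.** *Let $W$ be a normal complex space, $w_0\in W$, and $p:W\to\mathbb C^k$ a holomorphic map with $p(w_0)=0$. Let $B\subset W$ be a nowhere dense analytic set such that $W\setminus B$ is smooth and $p$ is a submersion on it. Let $u\in\mathcal O(W)$ be basic on $W\setminus B$, and suppose that all $D^\alpha u$ extend holomorphically to $W$. Then $u=f\circ p$ near $w_0$, for some holomorphic germ $f$ at $0\in\mathbb C^k$.*

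*Proof.* By an *arc* we mean a holomorphic map $\gamma$ from a neighbourhood of the closed unit disc to $W$, with $\gamma(0)=w_0$ and $\gamma(s)\notin B$ for $s\ne0$. The germ $(W,w_0)$ is irreducible. By curve selection, arcs exist, and a germ of a function at $w_0$ that vanishes on all arcs is zero.

Fix an arc $\gamma$. Near each point of the compact set $\gamma(\{|s|=1\})$, the function $u$ is a holomorphic function of $p$. Cauchy's inequalities give constants $C,L$ such that
$$|D^\alpha u|\le C\,\alpha!\,L^{|\alpha|}$$
on this compact set, for all $\alpha$. By the maximum principle for $(D^\alpha u)\circ\gamma$, the same bounds hold at $w_0$. Hence
$$f(z)=\sum_\alpha \frac{D^\alpha u(w_0)}{\alpha!}\,z^\alpha$$
converges near $0$.

Put $u'=u-f\circ p$. All $D^\alpha u'$ are holomorphic near $w_0$ and vanish at $w_0$. For any arc $\gamma$ we have, near $s=0$,
$$\frac{d}{ds}\big((D^\alpha u')\circ\gamma\big)=\sum_j\big((D_jD^\alpha u')\circ\gamma\big)\,\frac{d(p_j\circ\gamma)}{ds}.$$
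So if all the functions $(D^\alpha u')\circ\gamma$ vanish at $0$ to order at least $\ell\ge1$, then they all vanish to order at least $\ell+1$. By induction $u'\circ\gamma=0$. Therefore $u'=0$ near $w_0$. ∎

If $\operatorname{codim}B\ge2$, the hypothesis on the $D^\alpha u$ holds automatically, by normality.

**Lemma 2.** *If $g$ and $g'$ both define $\mathcal F$ near $x$, then $g'=\psi\circ g$ near $x$ for a biholomorphic germ $\psi$.*

*Proof.* Apply Lemma 1 to the components of $g'$, with $p=g-g(x)$ and $B=S$. This gives $g'=\psi\circ g$. If $e,e'$ are the units attached to $g,g'$, then $(\det d\psi)\circ g=e'/e$, which does not vanish. ∎

The third lemma is an elementary case of Rothstein's extension theorem. Let $\Omega'\subset\mathbb C^{d-2}$ be a convex domain, and let $P_c\subset\mathbb C^q$ be a ball centred at $0$. Put
$$\Omega=\Omega'\times\{b\in\mathbb C^2:|b|<\rho\},\qquad H=\Omega'\times\{\rho/2<|b|<\rho\}.$$

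**Lemma 3.** *Let $M\subset H\times P_c$ be a nonempty analytic set of pure dimension $d$, proper over $H$. Then there is an analytic set $Z\subset\Omega\times P_c$ of pure dimension $d$, finite over $\Omega$, whose part over $H$ is $M$. Every irreducible analytic subset of $Z$ of dimension at least $d-1$ meets $M$.*

*Proof.* The map $M\to H$ is a finite branched covering. Let $c^1(z),\dots,c^\nu(z)$ be its sheets, and consider
$$\Pi(z;c,\lambda)=\prod_{j=1}^{\nu}\lambda\big(c-c^j(z)\big),\qquad c\in\mathbb C^q,\quad\lambda\in(\mathbb C^q)^*.$$
This is a polynomial in $(c,\lambda)$ whose coefficients are holomorphic on $H$. The set $M$ consists of the $(z,c)$ at which $\Pi$ vanishes for all $\lambda$ [Ch, §4].

By Hartogs' theorem the coefficients extend to $\Omega$. The same equations then define an analytic set $Z'\subset\Omega\times\mathbb C^q$. Taking coordinate functions for $\lambda$ gives a monic equation for each coordinate of $c$, so $Z'\to\Omega$ is finite. Let $Z$ be the union of the $d$-dimensional components of $Z'$. Its part over $H$ is $M$.

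Suppose that a point $(z',b,c)$ of $Z$ has $c\notin P_c$. Choose $\lambda$ of norm one with $\lambda(c)=|c|$. Let $Y$ be an irreducible component, through this point, of the slice of $Z$ over $z'\in\Omega'$. Then $\dim Y=2$, so $Y$ maps onto the ball $\{|b|<\rho\}$. Over the shell $\{\rho/2<|b|<\rho\}$, the function $|\lambda|$ is smaller than the radius of $P_c$. It therefore attains its maximum on $Y$, at a point over $\{|b|\le\rho/2\}$. By the maximum principle $\lambda$ is constant on $Y$, a contradiction. Thus $Z\subset\Omega\times P_c$.

Finally, an irreducible analytic subset of $Z$ of dimension at least $d-1$ projects onto $\Omega$ or onto a nonempty hypersurface $\{\varphi=0\}$, with $\varphi\in\mathcal O(\Omega)$. Such a hypersurface meets $H$, since otherwise $1/\varphi$ would extend holomorphically to $\Omega$. ∎

## 3. Continuing the graph of the foliation

We begin the proof of Theorem B. The statement is local. We may assume that $X$ is a ball about $0\in\mathbb C^n$, that $0\in E$, and that $\omega$ is defined on $X$. Put $m=n+r$.

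**Proposition.** *There are a normal complex space $W$ of pure dimension $m+1$, holomorphic maps $x,y:W\to X$, and an open set $W^*\subset W$ with the following properties.*

- **(P1)** *Every irreducible component of $W$, and every irreducible hypersurface of $W$, meets $W^*$.*
- **(P2)** *Near each $w\in W^*$ we have $g\circ x=g\circ y$, where $g$ defines $\mathcal F$ on an open subset of $X\setminus E$ containing $x(w)$ and $y(w)$.*
- **(P3)** *There is a nowhere dense analytic set $B\subset W$ such that $W\setminus B$ is smooth and $x,y$ are submersions from $W\setminus B$ to $X\setminus(S\cup E)$.*
- **(P4)** *There is $w_0\in W$ with $x(w_0)=0$ and $y(w_0)\notin E$.*

*Proof.* We use coordinates $(x,v,t)\in\mathbb C^n\times\mathbb C^n\times\mathbb C$ and set $y=x+tv$.

**Step 1: the graph away from $E$.** Let $g$ define $\mathcal F$ on an open set $V\subset X\setminus E$. Put
$$V^\sharp=\{(x,v,t):x,y\in V\},$$
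$$G_g^\circ=\{(x,v,t)\in V^\sharp:\ t\ne0,\ \ x,y\notin S,\ \ g(x)=g(y)\}.$$
Where $t\ne0$, the functions $(x,y,t)$ are coordinates. So $G_g^\circ$ is a manifold of dimension $2n+1-q=m+1$, on which $x$ and $y$ are submersions.

Let $G_g$ be the closure of $G_g^\circ$ in $V^\sharp$. It is the closure of a difference of analytic sets, hence analytic, and it has pure dimension $m+1$. Near a point $(x_1,v_1,0)$, both $x$ and $y$ are close to $x_1$. By Lemma 2, the germ of $G_g$ at such a point does not depend on $g$.

To glue these sets, choose locally finite open covers $V_i'\Subset V_i$ of $X\setminus E$, with defining maps $g_i$ on $V_i$. Let $\mathcal N$ be the set of points $(x,v,t)$ with $x\in X\setminus E$ such that

- the point lies in $V_i^\sharp$ for every $i$ with $x\in\overline{V_i'}$, and
- for these $i$, the germs of the $G_{g_i}$ at the point coincide.

Then $\mathcal N$ is an open neighbourhood of $(X\setminus E)\times\mathbb C^n\times\{0\}$. The common germs form a closed analytic set $G\subset\mathcal N$ of pure dimension $m+1$, which is locally equal to some $G_g$.

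We need a description of $G$ over the regular points. The map
$$\Phi(x,v,t)=\frac{g(x+tv)-g(x)}{t}$$
is holomorphic on $V^\sharp$, and $\Phi(x,v,0)=dg_x(v)$. Near a point $(x_1,v_1,0)$ with $x_1\notin S$, the derivative $\partial\Phi/\partial v$ is surjective. Hence $\{\Phi=0\}$ is a manifold there, on which $t$ is a submersion, and so it coincides with $G$. We conclude:

> (a) If $x_1\notin S\cup E$, then $G$ is smooth at each of its points of the form $(x_1,v_1,0)$. Moreover $G$ contains $(x,0,t)$ for all $(x,t)$ near $(x_1,0)$.

**Step 2: extension across $E$.** The function $t$ does not vanish identically on any component of $G$. So $C=G\cap\{t=0\}$ is an analytic subset of $(X\setminus E)\times\mathbb C^n$ of pure dimension $m$. The set $\Sigma=E\times\mathbb C^n$ satisfies
$$\dim\Sigma\le(r-2)+n=m-2.$$
By the Remmert–Stein theorem, the closure $\overline C$ is analytic in $X\times\mathbb C^n$, of pure dimension $m$. By (a) it contains the origin.

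Choose generic linear coordinates $(a,b,c)\in\mathbb C^{m-2}\times\mathbb C^2\times\mathbb C^q$ on the space $\mathbb C^{2n}$ of pairs $(x,v)$. The origin is then isolated both in $\overline C\cap\{a=0,\ b=0\}$ and in $\Sigma\cap\{a=0\}$.

Choose small balls $P_c$, $P_b=\{|b|<\rho\}$ and $P_a$, centred at $0$, in this order. Write $P=P_a\times P_b\times P_c$ and $R=\{\rho/2<|b|<\rho\}$. By compactness we can arrange that $\overline P\subset X\times\mathbb C^n$ and
$$\overline C\cap(\overline P_a\times\overline P_b\times\partial P_c)=\emptyset,\qquad \Sigma\cap(\overline P_a\times\overline R\times\overline P_c)=\emptyset.\tag{1}$$
By the first condition, $\overline C\cap P\to P_a\times P_b$ is finite. Hence:

> (b) Every irreducible component of $\overline C\cap P$ maps onto $P_a\times P_b$.

By (1) and compactness, a small enough disc $\Delta=\{|t|<\delta\}$ has the following three properties:

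- the set $\overline P_a\times\overline R\times\overline P_c\times\Delta$ lies in $\mathcal N$;
- the set $G$ does not meet $\overline P_a\times\overline R\times\partial P_c\times\Delta$;
- the map $y$ sends $P\times\Delta$ into $X$.

Thus
$$M=G\cap(P_a\times R\times P_c\times\Delta)$$
is analytic of pure dimension $m+1$ and proper over $P_a\times R\times\Delta$. It is nonempty by (b). Apply Lemma 3 with $\Omega'=P_a\times\Delta$ and $d=m+1$. We obtain an extension $Z\subset P\times\Delta$ of $M$.

**Step 3: $Z$ contains the diagonal.** We claim that
$$\{v=0\}\cap(P\times\Delta)\subset Z.\tag{2}$$
Choose $x_1\notin S\cup E$ with $(x_1,0)\in P$. The set
$$A=\{(x,v)\in\overline C\cap P:\ x\notin S\cup E\}$$
is a manifold, since it is open in the total space of the tangent bundle of the leaves. It is also the complement of an analytic subset in $\overline C\cap P$. Let $A_1$ be its connected component through $(x_1,0)$. Then $A_1$ is dense in an irreducible component of $\overline C\cap P$. By (b), it meets $P_a\times R\times P_c$.

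Consider the points of $A_1\times\{0\}$ at which the germ of $G$ is contained in $Z$. They form an open set, which is nonempty because $M\subset Z$. By (a), $G$ is smooth along $A_1\times\{0\}$, so this set is also closed, by the identity theorem. It therefore contains $(x_1,0,0)$.

By (a) again, $Z$ contains a nonempty open subset of the connected manifold $\{v=0\}\cap(P\times\Delta)$. This proves (2).

**Step 4: the four properties.** Let $W\to Z$ be the normalization, and let $W^*$ be the preimage of $M$. We keep the names $x,y$ for the induced maps $W\to X$.

Property (P1) follows from the last assertion of Lemma 3, since normalization is finite. Property (P2) holds because $M$ is locally some $G_g$.

The points of $W$ at which one of the conditions in (P3) fails form an analytic set $B$. Each component of $W$ meets $W^*$, so it contains points at which $W$ is locally some $G_g^\circ$. These points are not in $B$. This proves (P3).

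Finally, fix $t_0\in\Delta\setminus\{0\}$. By (2), the analytic set $Z\cap\{x=0,\ t=t_0\}$ is nonempty. Its dimension is at least $(m+1)-(n+1)=r$. The map $y=t_0v$ embeds it in $X$. Since $\dim E<r$, the image is not contained in $E$. This proves (P4). ∎

## 4. Proof of Theorems A and B

We now take a defining map at $y(w_0)$ and carry it along $W$ to $x(w_0)=0$. We use the following observation twice.

> (∗) Let $Y\subset W$ be a nowhere dense analytic set containing $\operatorname{Sing}W$. Let $\Gamma$ be a closed analytic subset of $W\setminus Y$ of pure codimension one. If $\Gamma\subset B$ and $\Gamma\cap W^*=\emptyset$, then $\Gamma=\emptyset$.

Indeed, an irreducible component of $\Gamma$ would be an irreducible component of $B\setminus Y$. It would therefore be dense in an irreducible hypersurface of $W$. By (P1), it would meet the open set $W^*$.

**Step 1: there is a nowhere vanishing $h\in\mathcal O(W)$ with**
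$$y^*\omega=h\,x^*\omega\quad\text{on }W_{\rm reg}.\tag{3}$$

By (P2), locally on $W^*\cap W_{\rm reg}$ we have $(e\circ y)\,y^*\omega=(e\circ x)\,x^*\omega$, where $e$ is a unit. By (P1) and the identity theorem, $x^*\omega$ and $y^*\omega$ are proportional on all of $W_{\rm reg}$. By (P3), neither form has a zero outside $B$.

So (3) holds with $h$ meromorphic on $W_{\rm reg}$. The zeros and poles of $h$ lie in $B$ and avoid $W^*$. By (∗), with $Y=\operatorname{Sing}W$, there are none. By normality, $h$ and $1/h$ extend holomorphically to $W$.

**Step 2: the transported first integrals have holomorphic derivatives.**

Let $w\in W$ satisfy $y(w)\notin E$. Choose $g$ defining $\mathcal F$ near $y(w)$, with unit $e$, and put $u=g\circ y$ near $w$. By (3),
$$du_1\wedge\dots\wedge du_q=(e\circ y)\,h\;x^*\omega.\tag{4}$$
Outside $B$ the $du_i$ are independent, and (4) shows that they vanish on $\ker dx$. So the $u_i$ are basic for the submersion $x$, and the functions $D^\alpha u_i$ are defined outside $B$.

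These functions are meromorphic on the part of $W_{\rm reg}$ where $u$ is defined. To see this, take local coordinates on $W_{\rm reg}$ and an $n\times n$ minor of $dx$ that is not identically zero. Cramer's rule then expresses each $D_j$, acting on basic functions, as a meromorphic vector field.

Put $Y=\operatorname{Sing}W\cup y^{-1}(E)$, and fix $k\ge1$. Near each $w\in W\setminus Y$, let $\Gamma_k$ be the union of the polar sets of the $D^\alpha u_i$, for $|\alpha|\le k$ and $1\le i\le q$.

This set does not depend on $g$. By Lemma 2, another choice replaces $u$ by $\psi\circ u$, with $\psi$ biholomorphic. By the chain rule, $D^\alpha(\psi\circ u)$ is a polynomial in the $D^\beta u_i$ with $|\beta|\le|\alpha|$, and its coefficients are holomorphic. The same holds for $\psi^{-1}$.

Thus $\Gamma_k$ is a well-defined closed hypersurface of $W\setminus Y$, possibly empty, and it lies in $B$. At a point of $W^*$ we may use the map $g$ from (P2). Then
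$$D^\alpha(g_i\circ y)=D^\alpha(g_i\circ x)=(\partial^\alpha g_i)\circ x$$
is holomorphic. So $\Gamma_k$ avoids $W^*$, and (∗) gives $\Gamma_k=\emptyset$ for every $k$.

**Step 3: descent.**

Take $w=w_0$ from (P4), and form $u=g\circ y$ near $w_0$. There $Y=\operatorname{Sing}W$. By Step 2 and normality, all $D^\alpha u_i$ are holomorphic on one fixed neighbourhood of $w_0$. Lemma 1 gives a holomorphic map $f=(f_1,\dots,f_q)$ on a ball about $0\in X$ such that
$$u=f\circ x\quad\text{near }w_0.$$

The map $x$ is a submersion on a dense open set. So by (4), the forms $df_1\wedge\dots\wedge df_q$ and $\omega$ are proportional on a nonempty open subset of this ball, and hence on the whole ball. Write
$$df_1\wedge\dots\wedge df_q=e_0\,\omega.$$
The function $e_0$ is holomorphic outside $S$. Since $\operatorname{codim}S\ge2$, it is holomorphic on the ball.

By (4), $e_0\circ x=(e\circ y)\,h$ outside $B$ near $w_0$. By continuity this also holds at $w_0$, so
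$$e_0(0)=e(y(w_0))\,h(w_0)\ne0.$$
Hence $f$ defines $\mathcal F$ near $0$. This proves Theorem B. Theorem A follows by shrinking $X$ and taking $E=S$. ∎

## 5. Consequences

### The dimension of the singular set

*Proof of Corollary 1.* Let $S_1$ be an irreducible component of $S$. If $\dim S_1\ge r-1$, there is nothing to prove. Otherwise choose a point of $S_1$ that lies on no other component.

By Theorem A, near this point $S$ is the locus where a holomorphic $q\times n$ matrix, namely $df$, has rank less than $q$. Every component of such a locus has codimension at most $n-q+1$. Hence $\dim S_1\ge q-1$. ∎

### A stronger form of Malgrange's theorem

**Corollary 2.** *Suppose that $\operatorname{codim}S\ge3$ and that the conormal sheaf is locally free outside an analytic set $E$ with $\dim E\le r-2$. Then $\mathcal F$ is Frobenius everywhere.*

*Proof.* Apply Malgrange's theorem on $X\setminus E$, and then Theorem B. ∎

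### Baum–Bott residues

Let $S_0$ be a compact connected component of $S$. Let $\varphi$ be a homogeneous polynomial in the Chern classes, of degree $d$ with $q<d\le n$. Baum and Bott [BB] define a residue
$$\operatorname{Res}_\varphi(\mathcal F,S_0)\in H_{2n-2d}(S_0;\mathbb C).$$
They conjecture that it is rational when $\varphi$ has rational coefficients and $d>q+1$. For earlier work on this conjecture see [Su, BS, CSe].

**Corollary 3.** *If $\dim S_0\le r-2$, then $\operatorname{Res}_\varphi(\mathcal F,S_0)$ is rational for every $\varphi$ with rational coefficients.*

*Proof.* We combine Theorem A with the comparison method of [Su]. Let $V$ be a small neighbourhood of $S_0$ that deformation retracts onto $S_0$. By Theorem A, it is covered by domains of defining maps $g$.

By Lemma 2, the matrices $(d\psi)\circ g$ are the transition matrices of a rank $q$ vector bundle $N$ on $V$. The maps $dg$ glue to a morphism $T_V\to N$. Outside $S_0$, this morphism identifies $N$ with the normal bundle of $\mathcal F$.

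Patch the trivial connections of these trivializations by a partition of unity. We obtain a connection $\nabla$ on $N$ whose local matrices are smooth combinations of $dg_1,\dots,dg_q$. Hence $\nabla$ is a basic connection outside $S_0$, in the sense of [BB]. Its curvature lies in the ideal generated by the $dg_i$. Since $d>q$, the form $\varphi(\nabla)$ vanishes on all of $V$.

As in [BB], resolve $T_V/T_{\mathcal F}$ by real analytic vector bundles $\mathcal E_\ell\to\dots\to\mathcal E_0$. Choose connections $\nabla_i$ on them that are compatible with $\nabla$ outside a compact neighbourhood of $S_0$. Put
$$c(\nabla_\bullet)=\prod_ic(\nabla_i)^{(-1)^i}.$$
By definition, the residue is Poincaré dual to the class of the compactly supported form $\varphi(\nabla_\bullet)$.

Write $c(\nabla_\bullet)=c(\nabla)(1+\kappa_1+\kappa_2+\cdots)$. The complex $\mathcal E_\ell\to\dots\to\mathcal E_0\to N$, completed by zeros, is exact outside $S_0$. It therefore defines a compactly supported $K$-theory class. The forms $\kappa_j$ have compact support and represent the Chern classes of this class, which lie in $H_c^{2j}(V;\mathbb Q)$. Expanding gives
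$$\varphi(\nabla_\bullet)=\varphi(\nabla)+\sum_{j\ge1}\kappa_j\wedge\theta_j,$$
where the $\theta_j$ are rational polynomials in Chern forms on $V$. The first term is zero, and the others represent rational classes. ∎

### Poisson structures

Let $\pi$ be a holomorphic Poisson structure of generic rank $r>0$ on a connected $n$-manifold. Its *degeneracy locus* is the set where the rank is less than $r$. On a Fano manifold, some component of this locus has dimension at least $r-1$. This is the top case of Bondal's conjecture, due to Polishchuk and Beauville [Po, Be]. The following bound is local and applies to every component.

**Corollary 4.** *Every irreducible component of the degeneracy locus has dimension at least $r-1$ if $n\ne r+1$, and at least $r-2$ if $n=r+1$.*

*Proof.* Put $q=n-r$. If $q=0$, the locus is a divisor. So let $q\ge1$. A component $Y$ that violates the bound has codimension at least $\max(q+2,4)$.

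Work near a smooth point of $Y$ that lies on no other component. The saturation of the image of $\pi^\sharp:\Omega^1_X\to T_X$ is a foliation of dimension $r$, with singular set contained in $Y$. By Theorem A it is defined by a map $f$. The complex of free modules
$$0\to\mathcal O^q\xrightarrow{\ (df)^t\ }\Omega^1_X\xrightarrow{\ \pi^\sharp\ }T_X\xrightarrow{\ df\ }\mathcal O^q\to0$$
is exact outside $Y$.

Localize at the prime ideal of $Y$. We obtain a free complex of length $3$, with homology of finite length, over a regular local ring of dimension at least $4$. By the acyclicity lemma [PS], it is a resolution of the cokernel of its last map. A nonzero module of finite length over this ring has projective dimension at least $4$, so this cokernel is zero.

The localized complex is therefore split exact. Thus $\pi$ has rank $r$ at a general point of $Y$, a contradiction. ∎

Both bounds are attained. For $r-1$, take $\big(\sum_i z_i\partial_{z_i}\big)\wedge\partial_w$ on $\mathbb C^{q+1}\times\mathbb C$. For $r-2$, take the linear Poisson structure on $\mathfrak{sl}_2^*$. In each case, form the product with symplectic $\mathbb C^{r-2}$.

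### Foliations transverse to spheres

The radial foliation by curves is transverse to every sphere centred at the origin. Ito and Scárdua studied the existence of such transverse foliations in codimension one; see for example [IS]. We can exclude all intermediate dimensions.

**Corollary 5.** *Let $\mathcal F$ be defined near a closed ball in $\mathbb C^n$, with $r,q\ge2$. Then $\mathcal F$ cannot be regular and transverse to the boundary sphere at all points of that sphere.*

*Proof.* Suppose that it is. The singular set inside the ball is a compact analytic set, hence finite. By Corollary 1 it is empty.

By transversality, there is a smooth section $\xi$ of $T_{\mathcal F}$ over the closed ball that points outward along the sphere. The orthogonal complement of $T_{\mathcal F}$ is a trivial bundle over the ball, so it has a nowhere zero section $\eta$. Let $\chi$ be a smooth function that is positive inside the ball and zero on the sphere.

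Then $\xi+\chi\eta$ has no zeros and points outward along the sphere. This contradicts the Poincaré–Hopf theorem. ∎
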